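\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\ccA}{\mathscr A}
\newcommand{\ccF}{\mathscr F}
\newcommand{\ccG}{\mathscr G}
\newcommand{\ccH}{\mathscr H}
\newcommand{\ccJ}{\mathscr J}
\newcommand{\cK}{\mathcal K}
\newcommand{\gen}[1]{\langle #1\rangle}
\let\phi=\varphi

\begin{document}
\title{The canonical girth Ramsey theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every ordered graph $F$ and every $n$ there is an ordered graph $H$ such that every colouring of the edges of $H$ yields a canonically coloured induced copy of $F$, although any $n$ vertices of $H$ induce part of a forest of copies of $F$. In particular, $H$ can have the same girth as $F$ whenever $F$ contains a cycle. This confirms a conjecture of Az\'ocar Carvajal, Basu, Reiher, R\"odl, Santos, and Schacht. The same holds for linear hypergraphs.

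We also obtain a version for arbitrary hypergraphs and colourings of arbitrary subhypergraphs, in which the copies are glued along parts of the coloured objects. For graphs the argument does not use the girth Ramsey theorem of Reiher and R\"odl and gives a short new proof of it.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Structural Ramsey theory}
All graphs and hypergraphs in this article are finite. We denote the set of induced copies of $F$ in $H$ by $\binom HF$. If the vertex sets are linearly ordered, then copies have to respect the orderings. By the induced Ramsey theorem, for every graph $F$ and every $r$ there is a graph $H$ such that each $r$-colouring of $E(H)$ is constant on some member of $\binom HF$. A recurring theme is that $H$ can be made to resemble $F$ locally. For the clique number and the odd girth this goes back to Ne\v set\v ril and R\"odl (see the survey~\cite{HK}). The girth was settled much later by Reiher and R\"odl~\cite{RR}, who in fact determined the local structure of Ramsey graphs.

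Their result also covers \emph{linear} hypergraphs, in which distinct edges share at most one vertex. Paths, cycles, and girth in hypergraphs are understood in the sense of Berge. Two copies of a linear hypergraph $F$ intersect \emph{cleanly} if they share at most one vertex or their common vertices form an edge of both. A \emph{forest of copies} of $F$ is a family of copies that can be enumerated so that each of them meets the union of its predecessors in at most one vertex or in a common edge. A \emph{partial $F$-forest} is an induced subhypergraph of the union of such a family. The girth Ramsey theorem provides, for given $F$, $r$, and $n$, a Ramsey hypergraph in which any $n$ vertices induce a partial $F$-forest~\cite[Theorem~1.6]{RR}.

\subsection{Canonical colourings}
For an ordered $k$-set $e$ let $e_j$ be its $j$-th smallest element. A colouring $\phi$ of a family of such sets, with any number of colours, is \emph{canonical} if there is a set $S\subseteq[k]$ such that
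\begin{equation}\label{eq:can}
\phi(e)=\phi(f)\quad\Longleftrightarrow\quad e_j=f_j\text{ for all }j\in S.
\end{equation}
For $k=2$ these are the monochromatic, min-, max-, and rainbow colourings. Erd\H os and Rado~\cite{ER} proved that every edge colouring of a large complete $k$-uniform hypergraph is canonical on a clique of prescribed size. For $\ccH\subseteq\binom HF$ we write $\ccH\xrightarrow{*}(F)$ if every colouring of $E(H)$ is canonical on some member of $\ccH$.

Induced versions preserving the clique number are due to Ne\v set\v ril and R\"odl~\cite{NRsel} and, for colourings of subgraphs, to Pr\"omel and Voigt~\cite{PV}. Kam\v cev and Schacht~\cite{KS} obtained clean intersections for cliques. Recently, Az\'ocar Carvajal, Basu, Reiher, R\"odl, Santos, and Schacht~\cite{ABRRSS} achieved clean intersections for all ordered graphs, while preserving the clique number, the odd girth, and distances. They conjectured that the girth can be preserved as well and that the local description from~\cite{RR} carries over. We prove this.

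\begin{thm}\label{thm:simple}
Let $F$ be an ordered graph or, more generally, an ordered linear $k$-uniform hypergraph, and let $n\in\mathbb N$. There are an ordered $k$-uniform hypergraph $H$ and a system $\ccH\subseteq\binom HF$ with clean intersections such that $\ccH\xrightarrow{*}(F)$ and any at most $n$ vertices of $H$ induce a partial $F$-forest.

In particular, $H$ can have the same girth as $F$ if $F$ contains a cycle, and arbitrarily large girth otherwise.
\end{thm}

One cannot obtain this from~\cite{RR} merely by using many colours, because the ordinary Ramsey property does not imply the canonical one (see~\cite[\S7.2]{ABRRSS} and~\cite{BMRRSS}).

Two further directions are proposed in~\cite[\S7.1]{ABRRSS}, namely general hypergraphs and colourings of subgraphs other than edges. Theorem~\ref{thm:main} below treats both at once, and it appears to be new even for a bounded number of colours. In that setting the iterated partite construction of Hubi\v cka and Ne\v set\v ril~\cite{HN} maps small parts of $H$ homomorphically to tree-like amalgams of copies of $F$ (see~\cite[Theorem~6.11]{HK}), whereas we obtain embeddings.

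\section{Overview of the proof}

From now on $n\ge4$. We control the local structure by means of the following standard notion.

\begin{dfn}
A \emph{hole} is an induced cycle of length at least four. A graph is \emph{$n$-chordal} if it has no hole of length at most $n$. The \emph{shadow} of a family $\ccF$ of sets is the graph on $\bigcup\ccF$ in which two vertices are adjacent if some member contains both. We call $\ccF$ \emph{$n$-acyclic} if its shadow is $n$-chordal and every clique of the shadow lies in a member. A family of hypergraphs is $n$-acyclic if the family of their vertex sets is.
\end{dfn}

\begin{fact}\label{fact:acyc}
Let $\ccF$ be $n$-acyclic.
\begin{enumerate}
\item[(i)] If $W\subseteq\bigcup\ccF$ and $|W|\le n$, then the maximal sets of the form $W\cap M$ with $M\in\ccF$ are the nodes of a tree in which, for each $w\in W$, the nodes containing $w$ form a subtree.
\item[(ii)] Suppose a walk of length less than $n$ in the shadow joins distinct vertices $a,b$ of a member $M$, has an inner vertex, and has no inner vertex in $M$. Then $a$ and $b$ lie together in a second member.
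\item[(iii)] Adding new vertices, each to a single member, preserves $n$-acyclicity.
\end{enumerate}
\end{fact}

\begin{proof}
The sets in (i) are the maximal cliques of a chordal graph, so a clique tree~\cite{G} serves. In (ii), a shortest such walk forms an induced cycle with $ab$. This cycle must be a triangle, and hence it lies in a member other than $M$. In (iii), the neighbourhood of a new vertex is a clique contained in its member.
\end{proof}

Let $A$ and $F$ be ordered hypergraphs, not necessarily uniform, and put $k=|V(A)|$. We identify copies of $A$ with their vertex sets, so that \eqref{eq:can} applies to colourings of $\binom FA$. A \emph{face} of $F$ is a set of vertices that has at most one element or is contained in a copy of $A$.

\begin{thm}\label{thm:main}
For all ordered hypergraphs $A$ and $F$ and all $n$ and $r$ there are an ordered hypergraph $H$ and a system $\ccH\subseteq\binom HF$ with $H=\bigcup\ccH$ such that
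\begin{enumerate}
\item[(a)] every colouring of $\binom HA$ is canonical on some member of $\ccH$, and every $r$-colouring of $\binom HA$ is constant on some member;
\item[(b)] any two distinct members of $\ccH$ meet in a face of both;
\item[(c)] $\ccH$ is $n$-acyclic.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:linear}
If $F$ is linear and $k$-uniform and $A$ is a single edge, then in Theorem~\ref{thm:main} we can require $\ccH$ to have clean intersections.
\end{thm}

For graphs, clause (b) already says that the intersections are clean. Only the case $k\ge3$ of Theorem~\ref{thm:linear} needs an additional argument, and only there do we use~\cite{RR}.

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Take $H$ and $\ccH$ from Theorem~\ref{thm:linear} and let $|W|\le n$. Let $W\cap V(F_1),\dots,W\cap V(F_t)$ be the nodes of the tree from Fact~\ref{fact:acyc}(i). Take disjoint copies of $F_1,\dots,F_t$ and, for every edge $ij$ of the tree, glue the $i$-th to the $j$-th along $V(F_i)\cap V(F_j)$. This gives a forest of copies, which maps homomorphically to $H$. By the subtree property, all copies of any $w\in W$ have been identified. Every edge of $H[W]$ lies in a node. Hence $H[W]$ is an induced subhypergraph of the forest.

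A forest of copies has the same girth as $F$, because a cycle using both sides of a gluing edge can be shortcut through that edge. As a cycle of length $\ell$ covers at most $k\ell$ vertices, the last assertion follows by taking $n$ large.
\end{proof}

In the setting of Theorem~\ref{thm:main}, the same argument embeds $H[W]$ into a tree-like amalgam of copies of $F$ glued along faces.

For graphs we also recover~\cite[Theorem~2.4]{ABRRSS}. If $W$ lies in no member of $\ccH$, then two adjacent nodes of the tree meet in a clique with at most two vertices that separates $H[W]$. So cliques and short holes lie in members. By Fact~\ref{fact:acyc}(ii), a short path that leaves a member and returns to it can be shortened by an edge of that member. Moreover, if $F$ is connected, has no separating vertex or edge, and $n\ge|V(F)|$, then $\ccH=\binom HF$.

We prove Theorem~\ref{thm:main} by a partite construction~\cite{NRpart}, which needs two ingredients. The first one is a partite lemma. A \emph{$k$-partite graph} comes with vertex classes $V_1,\dots,V_k$, and its copies are induced and respect the classes. Its \emph{cells} are its cliques of size $k$. For a cell $e$ we let $e_j$ be its vertex in $V_j$, so that \eqref{eq:can} makes sense. An \emph{$n$-system} for a $k$-partite graph $X$ is an $n$-acyclic family of copies of $X$ any two of which meet in a clique of both. It is \emph{canonising} if every colouring of the cells of its union is canonical on some member.

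\begin{prop}\label{prop:PL}
For all $k\ge1$ and $n$ there is $m=m(k,n)\ge n$ such that every $m$-chordal $k$-partite graph has a canonising $n$-system.
\end{prop}

The second ingredient is a Ramsey system without any acyclicity.

\begin{prop}\label{prop:base}
For all $A$, $F$, and $r$ there are an ordered hypergraph $G$ and a system $\ccG\subseteq\binom GF$ such that $\ccA=\bigcup_{F'\in\ccG}\binom{F'}A$ has the following properties.
\begin{enumerate}
\item[(i)] Every $\alpha\in\ccA$ meets every $F'\in\ccG$ in a face of $F'$.
\item[(ii)] Every colouring of $\ccA$ is canonical on some member of $\ccG$, and every $r$-colouring is constant on some member.
\end{enumerate}
\end{prop}

The main novelty is the proof of Proposition~\ref{prop:PL}. In \S\ref{sec:covers} we use finite groups to glue many copies of a graph in a locally tree-like way. In \S\ref{sec:PL} we contract one vertex class in a sparse random set of these copies. This creates no short holes and makes different vertices of that class behave alike. A second random choice then cleans the intersections. Proposition~\ref{prop:base} and Theorem~\ref{thm:main} are proved in \S\ref{sec:PC}, and Theorem~\ref{thm:linear} in \S\ref{sec:linear}.

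\section{Acyclic covers}\label{sec:covers}

\subsection{Groups without short coset cycles}
The next lemma is a version, for generators of prime order, of a theorem of Otto~\cite{O}. Related groups were built by Januszkiewicz and \'Swi\k atkowski~\cite{JS}. Our proof adapts Otto's chains of cosets to the tree counts underlying the Butcher group~\cite{B}; see also~\cite{SW} for the relation~\eqref{eq:reroot}.

\begin{lemma}\label{lem:group}
For every finite set $Z$, every prime $p$, and every $n$ there is a finite group $\Gamma$ generated by $Z$, in which each $z\in Z$ has order $p$, such that the subgroups $\Gamma_U=\gen U$ with $U\subseteq Z$ have the following properties.
\begin{enumerate}
\item[(i)] There is an endomorphism $\rho_U$ fixing $U$ pointwise and sending $Z\setminus U$ to $1$. In particular, $\Gamma_U\cap\Gamma_{U'}=\Gamma_{U\cap U'}$.
\item[(ii)] If $1\le m\le n$, $h_j\in\Gamma_{U_j}$ for $j\in[m]$, and $h_1\cdots h_m=1$, then some $j\in[m]$ satisfies $h_j\in\Gamma_{U_{j-1}\cap U_j}\Gamma_{U_j\cap U_{j+1}}$, where $U_0=U_{m+1}=\varnothing$.
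\end{enumerate}
\end{lemma}

\begin{proof}
We consider rooted trees whose vertices are labelled by $Z$, adjacent vertices having different labels. Put $d_1=1$ and $d_c=nd_{c-1}^n$. A tree is \emph{admissible} if each of its subtrees that uses exactly $c$ labels has at most $d_c$ vertices. There are finitely many admissible trees.

For a word $w=z_1\cdots z_\ell$ over $Z$ let $T(w)\in\mathbb F_p$ count the maps $f\colon V(T)\to[\ell]$ such that each vertex $v$ has the label $z_{f(v)}$ and $f$ increases along every edge towards the root. Sorting the maps by the part sent into $w'$ gives
\begin{equation}\label{eq:chen}
T(ww')=\sum_R R(w')\prod_{T'}T'(w).
\end{equation}
Here $R$ is empty (with value $1$) or a subtree containing the root, and $T'$ runs over the components of $T-R$. Next, let $\widetilde T$ arise from $T$ by moving the root $v$ to a neighbour $v'$, and let $T_v$ and $T_{v'}$ be the components of $T-vv'$, rooted at $v$ and $v'$. Since $v$ and $v'$ have different labels,
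\begin{equation}\label{eq:reroot}
T(w)+\widetilde T(w)=T_v(w)\,T_{v'}(w).
\end{equation}

By \eqref{eq:chen}, agreeing on all admissible trees is a congruence on words. Let $\Gamma$ be the quotient. All trees vanish on $z^p$ and on the empty word, and the one-vertex tree labelled $z$ separates the lower powers of $z$. So $\Gamma$ is a finite group in which $z$ has order $p$. Deleting the letters outside $U$ preserves $T(w)$ if all labels of $T$ are in $U$, and turns it into $0$ otherwise. This proves (i). We next show that
\begin{equation}\label{eq:sep}
\parbox{0.82\textwidth}{if $g,g'\in\Gamma$ agree on all admissible trees whose root label is not in $U$, then $g\Gamma_U=g'\Gamma_U$.}
\end{equation}
By \eqref{eq:chen}, right multiplication by $\Gamma_U$ does not affect these values, so we may assume $\rho_U(g)=\rho_U(g')=1$. Then $g$ and $g'$ vanish on all trees labelled within $U$. Any other tree can be re-rooted at a label outside $U$, and by \eqref{eq:reroot} this changes its value only by terms involving smaller trees. Induction on the size of the tree yields $g=g'$.

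Suppose now that the conclusion of (ii) fails, and write $h_j$ as a word $w_j$ over $U_j$. For $j=1,\dots,m$ we construct a tree $D_j$ with root label in $U_j\setminus U_{j+1}$ which vanishes on all prefixes of $w_1\cdots w_{j-1}$ but not on $w_1\cdots w_j$.

Put $P=U_{j-1}\cap U_j$, $Q=U_j\cap U_{j+1}$, and $g=\rho_P(h_1\cdots h_{j-1})h_j\in\Gamma_{U_j}$. As $g\notin\Gamma_P\Gamma_Q$, statement \eqref{eq:sep} gives an admissible tree $T_j$ with root label outside $Q$ and $T_j(g)\ne T_j(\rho_P(g))$. Necessarily all its labels are in $U_j$, not all of them are in $P$, and $T_j(g)\ne0$. Let $D_1=T_1$. For $j\ge2$ obtain $D_j$ from $T_j$ by attaching a copy of $D_{j-1}$, as a child, to each of the $s\ge1$ vertices whose label is not in $U_{j-1}$.

Consider one of these vertices, and a position in $w_1\cdots w_j$ to which it is mapped. This position is not in $w_{j-1}$. If it lies before $w_{j-1}$, then the attached tree contributes the factor $0$. If it lies in $w_j$, then the attached tree contributes $a=D_{j-1}(w_1\cdots w_{j-1})\ne0$, because its root label does not occur in $w_j$. Thus $D_j$ vanishes on the prefixes of $w_1\cdots w_{j-1}$, and $D_j(w_1\cdots w_j)=a^sT_j(g)\ne0$.

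It remains to check that $D_m$ is admissible, for then $h_1\cdots h_m\ne1$. This tree consists of copies of $T_1,\dots,T_m$, arranged in $m$ levels. If an edge leaves a copy of $T_l$, then its other end has a label outside $U_l$. So if a subtree with $c$ labels meets several copies, then its part in each of them has at most $c-1$ labels and at most $d_{c-1}$ vertices. Since at most one copy is attached to each vertex, the subtree has at most $d_{c-1}+\dots+d_{c-1}^m\le d_c$ vertices.
\end{proof}

\subsection{Covers}
Let $(L_z)_{z\in Z}$ be a family of proper subsets of a finite set $V$, called \emph{pieces}, and let $\Gamma$ be given by Lemma~\ref{lem:group}. For $s\subseteq V$ put $Z(s)=\{z\in Z\colon s\subseteq L_z\}$. For $v\in V$ and $\gamma\in\Gamma$ define
\[
v^\gamma=\bigl(v,\gamma\Gamma_{Z(\{v\})}\bigr)\qquad\text{and}\qquad s^\gamma=\{v^\gamma\colon v\in s\}.
\]
The sets $V^\gamma$ are the \emph{sheets} of the \emph{cover} of $V$ along these pieces. By Lemma~\ref{lem:group}(i),
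\begin{equation}\label{eq:same}
s^\gamma=s^\delta\quad\Longleftrightarrow\quad\gamma^{-1}\delta\in\Gamma_{Z(s)}.
\end{equation}
If $\gamma\ne\delta$ and $U$ is the least set with $\gamma^{-1}\delta\in\Gamma_U$, then $V^\gamma\cap V^\delta=\bigl(\bigcap_{z\in U}L_z\bigr)^\gamma$. So \emph{distinct sheets meet in an intersection of one or more pieces}.

\begin{lemma}\label{lem:cover}
The sheets form an $n$-acyclic family.
\end{lemma}

\begin{proof}
Let $3\le m\le n$, and let $s_1,\dots,s_m$ be sets with $s_j\cup s_{j+1}\subseteq V^{\gamma_j}$ for all $j\in\mathbb Z/m\mathbb Z$. We claim that some sheet contains three consecutive ones. Let $U_j$ be the value of $Z(\cdot)$ at the projection of $s_j$ to $V$. Then $h_j=\gamma_{j-1}^{-1}\gamma_j\in\Gamma_{U_j}$ and $h_1\cdots h_m=1$. So for some $j$ we have $h_j=ab$ with $a\in\Gamma_{U_{j-1}\cap U_j}$ and $b\in\Gamma_{U_j\cap U_{j+1}}$. The sheet indexed by $\gamma_{j-1}a=\gamma_jb^{-1}$ contains $s_{j-1}\cup s_j\cup s_{j+1}$.

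Applied to singletons, the claim excludes holes of length at most $n$. A minimal clique lying in no sheet would have the form $R\cup\{v_1,v_2,v_3\}$, and it is excluded by taking $s_j=R\cup\{v_j\}$.
\end{proof}

For a graph $Y$ on $V$ we let $\widehat Y$ be the union of the copies $Y^\gamma$ of $Y$ on the sheets. They are induced in $\widehat Y$, since $v^\gamma\mapsto v$ is a homomorphism.

\subsection{Gluing along convex sets}
A set of vertices $L$ in a graph, or the subgraph it induces, is \emph{$n$-convex} if it contains every induced path of length at most $n-2$ with both ends in $L$. Cliques are $n$-convex, intersections of $n$-convex sets are $n$-convex, and $n$-convexity is transitive. In an $n$-chordal graph, $L$ is $n$-convex if and only if the graph stays $n$-chordal upon adding a new vertex with neighbourhood $L$. Moreover, closed neighbourhoods in $n$-chordal graphs are $n$-convex.

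\begin{lemma}\label{lem:glue}
Let a graph $Y$ be the union of an $n$-acyclic family of $n$-chordal induced subgraphs $Y_i$, and suppose that $V(Y_i)\cap V(Y_j)$ is $n$-convex in $Y_j$ for all $i$ and $j$. Then $Y$ is $n$-chordal, every $Y_i$ is $n$-convex in $Y$, and every clique of $Y$ lies in some $Y_i$.
\end{lemma}

\begin{proof}
The last assertion is clear. For the others, fix $i$ and add to $Y_i$ a new vertex $\omega$ adjacent to all its vertices. The hypotheses persist, and it suffices to exclude a hole $C$ of length at most $n$ in the enlarged graph.

As $C$ lies in no single member, the tree given by Fact~\ref{fact:acyc}(i) for $V(C)$ has a leaf $Q=V(C)\cap V(Y_j)$ with a neighbour $Q'=V(C)\cap V(Y_l)$. The vertices of $Q\setminus Q'\ne\varnothing$ lie in no other node, so their neighbours on $C$ are in $Q$. Take a maximal arc of $C$ within $Q\setminus Q'$ and add its two neighbours on $C$. Since $C$ has a vertex outside $Q$, this gives an induced path in $Y_j$ of length at most $n-2$. Its ends belong to $Y_l$ and its inner vertices do not, which contradicts convexity.
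\end{proof}

\section{The canonical partite lemma}\label{sec:PL}

\subsection{Folding}
We need a sparse subset of $\Gamma$ whose dense parts cannot avoid a certain configuration.

\begin{lemma}\label{lem:Lambda}
Let $s\ge2$ and $\varepsilon>0$, let $p$ be a sufficiently large prime, and let $\Gamma$ be as in Lemma~\ref{lem:group} with $|Z|=s$. There is a nonempty set $\Lambda\subseteq\Gamma$, meeting every coset $\gamma\gen z$ at most once, with the following property. For every $C\subseteq\Lambda$ with $|C|\ge\varepsilon|\Lambda|$ there is some $\gamma\in\Gamma\setminus\Lambda$ such that all $s$ cosets $\gamma\gen z$ meet $C$.
\end{lemma}

\begin{proof}
Put $N=|\Gamma|\ge p^2$ and $t=\lfloor N/(2sp)\rfloor\ge N/(4sp)$. At least $(N/2)^t$ sequences in $\Gamma^t$ have no two terms in a common coset of any $\gen z$.

A \emph{box} is a set $\bigcap_{z\in Z}P_z$, where each $P_z$ is a union of left cosets of $\gen z$. There are at most $2^{sN/p}\le2^{4s^2t}$ boxes. So the number of sequences having at least $\varepsilon t$ terms in some box of size at most $N/p$ is at most
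\[
2^{4s^2t}\cdot2^t\cdot p^{-\varepsilon t}N^t<(N/2)^t.
\]
Let $\Lambda$ consist of the terms of a sequence of the first kind but not of the second. If $C\subseteq\Lambda$ and $|C|\ge\varepsilon t$, then the box $\bigcap_zC\gen z$ contains $C$. Hence it has more than $N/p>t$ elements, and one of them is outside $\Lambda$.
\end{proof}

\begin{lemma}\label{lem:fold}
Let $k\ge2$, let $X$ be an $n$-chordal $k$-partite graph, let $Z$ be one of its classes, and put $B=X-Z$. There is an $n$-chordal $k$-partite graph $Y$ with the following property. For every colouring $\phi$ of the cells of $Y$ there are an $n$-convex copy of $X$ and a colouring $\psi$ of the cells of the $(k-1)$-partite graph $B$ such that any cells $\sigma+z$ and $\sigma'+z'$ of this copy, with $z,z'\in Z$, satisfy
\[
\phi(\sigma+z)=\phi(\sigma'+z')\quad\Longrightarrow\quad\psi(\sigma)=\psi(\sigma'),
\]
and the converse implication holds whenever $z=z'$.
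\end{lemma}

\begin{proof}
We may assume that $B$ has $t\ge1$ cells. By adding pendant vertices to $Z$ we may also assume that $|Z|\ge2$ and that every vertex of $B$ has a neighbour in $Z$. Put $\varepsilon=1/(2t^{2t})$ and let $p$ be large. Form the cover $\widehat X$ along the closed neighbourhoods $L_z=N[z]$ for $z\in Z$, applying Lemma~\ref{lem:group} with $2n$ in place of $n$. By Lemmata~\ref{lem:cover} and~\ref{lem:glue}, $\widehat X$ is $n$-chordal and its sheets are $n$-convex.

The vertex $z^\gamma$ lies exactly in the sheets indexed by $\gamma\gen z$, and its closed neighbourhood is $L_z^\gamma$. So for the set $\Lambda$ from Lemma~\ref{lem:Lambda} the sets $Z^\lambda$ with $\lambda\in\Lambda$ are disjoint. Let $Y$ arise by contracting each of them to a single vertex $u_\lambda$, and let $q\colon\widehat X\to Y$ be the quotient map. The neighbourhood of $u_\lambda$ is $V(B^\lambda)$.

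\smallskip
{\bf Stage A:} \emph{$Y$ is $n$-chordal, and $q(X^\gamma)$ is an $n$-convex copy of $X$ for every $\gamma\notin\Lambda$.}

If $z^\gamma\in Z^\lambda$, then the sheets $X^\gamma$ and $X^\lambda$ meet exactly in $L_z^\gamma$. Hence $q$ maps $X^\gamma$ isomorphically onto an induced subgraph. Add a vertex $\omega$ joined to $X^\gamma$ in $\widehat X$, and to $q(X^\gamma)$ in $Y$. We regard $\omega$ as a new vertex of the sheet $X^\gamma$. The graph $\widehat X+\omega$ is $n$-chordal, and we have to show that $Y+\omega$ is $n$-chordal as well.

Suppose $C$ is a hole of length at most $n$ in $Y+\omega$. Lift each of its edges to $\widehat X+\omega$. This gives a closed walk of length at most $3n/2$ in the shadow of the sheets, in which every contracted vertex $u_\lambda$ of $C$ is replaced by one or two vertices of $Z^\lambda$.

Fix such a vertex $u_\lambda$ and let $c$ and $d\ne\omega$ be its neighbours on $C$. Put $c'=c$ if $c\ne\omega$. Otherwise let $c'\in Z^\lambda$ be the end of the lifted edge at $\omega$. Both $c'$ and $d$ lie in $X^\lambda$. Consider the part of the walk that joins them the long way round. It has an inner vertex, and as $C$ has no chord at $u_\lambda$, none of its inner vertices lies in $X^\lambda$. By Fact~\ref{fact:acyc}(ii), $c'$ and $d$ lie in a second sheet, and hence in some piece $L_z^\lambda$. If $c=\omega$, this forces $c'=z^\lambda$. In both cases $z^\lambda$ is adjacent to $c$ and $d$.

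No two contracted vertices are adjacent, so we can replace each $u_\lambda$ on $C$ by such a vertex $z^\lambda$. We obtain a cycle in $\widehat X+\omega$ which the homomorphism $q$ maps bijectively onto $C$. This cycle is a hole, a contradiction.

\smallskip
{\bf Stage B:} \emph{The colouring property.}

For $\lambda\in\Lambda$ define a colouring of the cells of $B$ by $\phi_\lambda(\sigma)=\phi(\sigma^\lambda+u_\lambda)$. A random map $\theta$ from the colours of $\phi$ to $[t^2]$ is injective on the image of $\phi_\lambda$ with probability at least $1/2$. Fix a map $\theta$ for which this holds for at least half of all $\lambda$. Among those there is a set $C$ with $|C|\ge\varepsilon|\Lambda|$ on which $\theta\circ\phi_\lambda$ is one and the same colouring $\psi$.

Lemma~\ref{lem:Lambda} gives $\gamma\notin\Lambda$ and elements $\lambda(z)\in C\cap\gamma\gen z$ for all $z\in Z$. In $q(X^\gamma)$ the cell $\sigma+z$ has the colour $\phi_{\lambda(z)}(\sigma)$. Applying $\theta$ yields the stated implication. The converse for $z=z'$ holds because $\theta$ is injective on the image of $\phi_{\lambda(z)}$.
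\end{proof}

\subsection{Cleaning}
The copies produced by folding may overlap heavily. We repair this by keeping only one copy in each sheet of a further cover. The counting is in the spirit of~\cite{NRprob}.

\begin{lemma}\label{lem:clean}
Let $X$ be a $k$-partite graph with at least two cells. Let $Y$ be an $(n+1)$-chordal $k$-partite graph such that every colouring of its cells is canonical on some $(n+1)$-convex copy of $X$. Then $X$ has a canonising $n$-system.
\end{lemma}

\begin{proof}
Let $X_1,\dots,X_t$ be the $(n+1)$-convex copies of $X$, and let $s$ be the number of cells of $Y$. Form the cover $\widehat Y$ along the cells, with a large prime $p$. In each sheet select the copy $X_{i(\gamma)}^\gamma$, where the indices $i(\gamma)\in[t]$ are independent and uniformly distributed.

Every cell of $\widehat Y$ lies in exactly $p$ sheets. So there are $s|\Gamma|/p$ cells, and each shares a sheet with at most $sp$ cells, itself included. Given a colouring, join two cells if they have the same colour and share a sheet. Choose a rooted spanning tree in each component and record the parent of every cell, a root being its own parent. This record determines, in every sheet, which cells have equal colours. There are at most $(sp)^{s|\Gamma|/p}$ records, and for each of them every sheet has at least one canonical copy $X_i^\gamma$. Thus the probability that some colouring is canonical on no selected copy is at most
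\[
\bigl((sp)^{s/p}(1-1/t)\bigr)^{|\Gamma|}<1.
\]
Fix a selection for which there is no such colouring. For every maximal clique $Q$ of $\widehat Y$ add a further copy of $X$, identifying a subset of one of its cells with $Q$ and using new vertices otherwise. Any two of all these copies meet in a clique of both. It remains to verify $n$-acyclicity.

Let $Y_i$ arise from $Y$ by making $V(X_i)$ complete. A hole of $Y_i$ through a new edge has no third vertex in $X_i$, so by convexity its length exceeds $n$. Also by convexity, a clique containing a new edge lies in $X_i$. Thus $Y_i$ is $n$-chordal, and each of its cliques is a clique of $Y$ or lies in $X_i$. Sheets meet in cliques of $\widehat Y$, so Lemma~\ref{lem:glue} applies to the graphs $Y_{i(\gamma)}^\gamma$. Their union is therefore $n$-chordal, and each of its cliques lies in a selected copy or in some $Q$. This union is the shadow of our family with the new vertices removed, and Fact~\ref{fact:acyc}(iii) completes the proof.
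\end{proof}

\subsection{Proof of the partite lemma}
An $n$-system for an induced subgraph of $X$ can be \emph{extended} to an $n$-system for $X$ by adding new vertices to each member. If $X$ is $n$-chordal, then by Lemma~\ref{lem:glue} the union of the extended system is $n$-chordal and its members are $n$-convex.

\begin{proof}[Proof of Proposition~\ref{prop:PL}]
If $X$ has at most one cell, then $\{X\}$ will do. Otherwise we argue by induction on $k$. For $k=1$ we apply Lemma~\ref{lem:clean} to an edgeless graph $Y$ with $|V(X)|^2$ vertices. By extending the resulting system for a single class we obtain, for arbitrary $k$, the following statement.
\begin{equation}\label{eq:vertex}
\parbox{0.82\textwidth}{For every $n$-chordal $k$-partite $X$ and $i\in[k]$ there is an $n$-chordal $X'$ such that every colouring of $V_i(X')$ is constant or injective on the $i$-th class of some $n$-convex copy of $X$.}
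\end{equation}

Now let $k\ge2$ and $i\in[k]$, and suppose that $X$ is $m(k-1,n)$-chordal. Extend a canonising $n$-system for $X-V_i$ to a system for $X$, and apply Lemma~\ref{lem:fold} to its union with $Z=V_i$. The colouring $\psi$ provided there is canonical on some member of the system for $X-V_i$. So we get an $n$-chordal graph in which every colouring $\phi$ yields an $n$-convex copy of $X$ and a set $S_i\subseteq[k]\setminus\{i\}$ such that, on this copy,
\begin{equation}\label{eq:Si}
\parbox{0.82\textwidth}{cells of the same colour agree in the classes indexed by $S_i$, and cells that agree in the classes indexed by $S_i\cup\{i\}$ have the same colour.}
\end{equation}

Put $n_k=n+1$, $n_{i-1}=m(k-1,n_i)$, and $m(k,n)=n_0$. Given an $n_0$-chordal graph $X$, let $X_0$ be obtained from \eqref{eq:vertex} for the first class and the parameter $n_0$. For $i=1,\dots,k$ obtain $X_i$ from $X_{i-1}$ by the previous paragraph, with the class $V_i$ and the parameter $n_i$. Every colouring of the cells of $X_k$ then yields an $(n+1)$-convex copy of $X_0$ on which \eqref{eq:Si} holds for all $i$.

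Let $S=S_1\cup\dots\cup S_k$. Cells of the same colour agree on $S$. If there is some $i\in S$, then $S_i\cup\{i\}\subseteq S$, so the converse holds too and the colouring is canonical. If $S=\varnothing$, then the colour of a cell depends only on its vertex in $V_1$, and \eqref{eq:vertex} gives a canonical copy of $X$. In both cases we have found an $(n+1)$-convex canonical copy of $X$ in $X_k$. Now apply Lemma~\ref{lem:clean}.
\end{proof}

\section{The partite construction}\label{sec:PC}

\subsection{The base}
Proposition~\ref{prop:base} is a variant of the theorem of Pr\"omel and Voigt~\cite{PV}. We derive it from the Ne\v set\v ril--R\"odl theorem~\cite{NR77,NR83}. Here a \emph{structure} is a finite ordered set with a fixed number of families of subsets of bounded size. It is \emph{irreducible} if any two vertices lie in a common set of one of these families.

\begin{thm}[Ne\v set\v ril and R\"odl]\label{thm:NR}
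Let $\cK$ be a class of structures defined by excluding irreducible induced substructures. For all $P,Q\in\cK$ and $r$ there is $R\in\cK$ such that every $r$-colouring of the copies of $P$ in $R$ is constant within some copy of $Q$.
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
Let $\cK$ consist of the structures with three families: edges of size at most $\max\{k,|V(F)|\}$, \emph{marked} $k$-sets, and \emph{blocked} sets of size between $2$ and $k$. We require that every marked set induces a copy of $A$ and contains no blocked set. Theorem~\ref{thm:NR} applies to $\cK$, and $\cK$ is closed under free amalgamation with any compatible ordering. Obtain $F^+\in\cK$ from $F$ by marking all copies of $A$ and blocking all non-faces of size at most $k$.

For any $G\in\cK$, the system $\ccG$ of copies of $F^+$ satisfies (i). The second half of (ii) is an instance of Theorem~\ref{thm:NR}, and we may take disjoint unions. So it suffices to find a member of $\cK$ in which every colouring of the marked sets is canonical on some copy of $F^+$. Suppose there is none.

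The \emph{type} of a pair $(e,f)$ of marked sets is the isomorphism type of the structure on $e\cup f$ with $e$ and $f$ distinguished. Apply Theorem~\ref{thm:NR} successively to all structures with at most $2k$ vertices, colouring their copies by the pattern of equal colours. This shows that every $Q\in\cK$ has a colouring that is canonical on no copy of $F^+$ and in which equality of colours depends only on the type of the pair. There are finitely many sets of types, and $\cK$ is closed under disjoint unions. Hence one set of types defines an equivalence relation $\sim$ on the marked sets of every member of $\cK$, and $\sim$ is not canonical on $F^+$.

Call two marked sets \emph{$j$-twins} if they differ only in their $j$-th vertices and no edge within their union contains both of these vertices. Up to swapping them, their type depends only on $j$. Let $I$ be the set of those $j$ for which $j$-twins are equivalent, and put $S=[k]\setminus I$. We reach a contradiction by showing that $e\sim f$ holds if and only if $e$ and $f$ agree on $S$.

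Suppose first that $e\sim f$ and, say, $e_j<f_j$. By amalgamation there are marked sets $e^0,\dots,e^k$ such that all pairs $(e^{l-1},e^l)$ have the type of $(e,f)$. Their $j$-th vertices increase, so $e^l_j\notin e^0$ for some $l$. Duplicate the vertex $e^l_j$ by free amalgamation, placing the duplicate immediately after it. This creates a $j$-twin $e'$ of $e^l$ such that $(e^0,e')$ has the type of $(e^0,e^l)$. Thus $e'\sim e^0\sim e^l$, and $j\in I$.

Suppose next that $e$ and $f$ agree on $S$. Start with $e$ and run through $j\in I$ in decreasing order. Each time, pass to a freely amalgamated $j$-twin of the current set whose new vertex lies immediately after $\max\{e_j,f_j\}$. After two such runs we have a marked set $h\sim e$ that is freely amalgamated with $e\cup f$ over the vertices in the positions $S$. Starting with $f$ instead gives $h'\sim f$, and $(h',f)$ has the same type as $(h,f)$. Hence $e\sim h\sim f$.
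\end{proof}

\subsection{Pictures}
Theorem~\ref{thm:main} is trivial if $F$ has at most one copy of $A$, so we assume that it has at least two. Fix $G$, $\ccG$, and $\ccA$ as in Proposition~\ref{prop:base}.

A \emph{picture} is a family of sets, called \emph{members}, together with a projection from their union to $V(G)$ that maps each member bijectively onto the vertex set of some $F'\in\ccG$. Thus the members are copies of $F$, and we require any two of them to meet in a face of both. The \emph{cells} of a picture are the copies of $A$ in its members. Each cell lies over some $\alpha\in\ccA$. Copies of pictures have to commute with the projections.

A colouring of the cells is \emph{regular} if for every $\alpha\in\ccA$ there is a set $S_\alpha\subseteq\alpha$ such that two cells over $\alpha$ have the same colour if and only if their parts over $S_\alpha$ coincide.

\begin{lemma}\label{lem:PC}
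For every $n$ there is $m$ such that for every $m$-acyclic picture $\Pi$ there is an $n$-acyclic picture in which every colouring of the cells is regular on some copy of $\Pi$.
\end{lemma}

\begin{proof}
It suffices to handle a single $\alpha\in\ccA$ and to repeat this $|\ccA|$ times. Let $m=m(k,n)$. The vertices over $\alpha$ induce an $m$-chordal $k$-partite subgraph $X$ of the shadow of $\Pi$. Every clique of the shadow lies in a member, so the cells of $X$ are exactly the cells of $\Pi$ over $\alpha$.

Take a canonising $n$-system for $X$ and extend each of its members, using new vertices, to a copy of $\Pi$. Let the new picture consist of the members of all these copies. Two members from different copies of $\Pi$ meet only over $\alpha$, and hence in a face of both by Proposition~\ref{prop:base}(i). The shadows of the copies of $\Pi$ form an $n$-acyclic family and meet in cliques. By Lemma~\ref{lem:glue} their union is $n$-chordal, and each of its cliques lies in a copy of $\Pi$, and therefore in a member. Finally, every colouring is canonical on the cells over $\alpha$ in one of the copies of $\Pi$.
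\end{proof}

\subsection{Comparing different constituents}
It remains to compare the colours of cells lying over different elements of $\ccA$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m$ be large enough for two applications of Lemma~\ref{lem:PC}, and let $p>|\ccA|^2$ be prime. For each $F'\in\ccG$ form an $m$-acyclic cover of $V(F')$ whose pieces are all subsets of copies of $A$ in $F'$. Its sheets form a picture. Let $\Pi_0$ be the disjoint union of more than $\max\{r,2^{|\ccA|}\}$ copies of each of these pictures. A regular colouring of $\Pi_0$ with at most $\max\{r,2^{|\ccA|}\}$ colours is then constant over each $\alpha$, since it is not injective on the pairwise disjoint cells over $\alpha$.

Apply Lemma~\ref{lem:PC} to $\Pi_0$ to obtain $\Pi_1$, and to $\Pi_1$ to obtain an $n$-acyclic picture $\Pi_2$. Let $\ccH$ consist of the members of $\Pi_2$ and let $H$ be their union, ordered so that the projection is weakly increasing. The members are induced in $H$, because the projection is a homomorphism and the members of $\ccG$ are induced in $G$. Clauses (b) and (c) hold by construction.

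Given an $r$-colouring, we find a copy of $\Pi_0$ in which the colour of a cell depends only on its projection. Proposition~\ref{prop:base}(ii) then gives a monochromatic member.

Now let $\phi$ be an arbitrary colouring. Pass to a copy of $\Pi_1$ on which $\phi$ is regular, with sets $S_\alpha$. For a cell $e$ of this copy lying over $\alpha$, let $\psi(e)$ be the set of all $\beta\in\ccA$ with $S_\beta=S_\alpha$ for which some cell of this copy over $\beta$ has the same colour and the same part over $S_\alpha$ as $e$. Pass further to a copy of $\Pi_0$ on which $\psi$ is regular. There $\psi$ takes a constant value $\psi_\alpha$ over each $\alpha$. We claim that cells $e$ and $f$ of the same member of this copy, lying over $\alpha$ and $\beta$ with $S_\alpha=S_\beta$, satisfy
\begin{equation}\label{eq:compare}
\phi(e)=\phi(f)\quad\Longleftrightarrow\quad\psi_\alpha=\psi_\beta.
\end{equation}
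Indeed, $e$ and $f$ have the same part over $S_\alpha$, which gives the forward implication. Conversely, $\beta\in\psi(f)=\psi(e)$ yields a cell $f'$ over $\beta$ with this same part and $\phi(f')=\phi(e)$. By regularity, $\phi(f')=\phi(f)$.

Choose $F'\in\ccG$ on which the colouring $\alpha\mapsto(S_\alpha,\psi_\alpha)$ is canonical, and consider one of the covers of $F'$ in our copy of $\Pi_0$. Let $\alpha,\beta\in\binom{F'}A$ satisfy $S_\alpha\not\subseteq S_\beta$, and let $z$ be the generator belonging to the piece $S_\beta$. As $\gamma$ runs through a coset of $\gen z$, the set $S_\beta^\gamma$ stays fixed while $S_\alpha^\gamma$ takes $p$ different values, by \eqref{eq:same}. So $\phi(\alpha^\gamma)=\phi(\beta^\gamma)$ holds for at most a fraction $1/p$ of all sheets.

Since $p>|\ccA|^2$, there is a sheet with $\phi(\alpha^\gamma)\ne\phi(\beta^\gamma)$ whenever $S_\alpha\ne S_\beta$. By \eqref{eq:compare}, two cells of this sheet have the same colour if and only if $(S_\alpha,\psi_\alpha)=(S_\beta,\psi_\beta)$. Hence this sheet is canonically coloured.
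\end{proof}

\section{Linear hypergraphs}\label{sec:linear}

Folding does not preserve linearity when $k\ge3$. We replace it by a variant of the extension process from~\cite{RR}, for which we need the following result~\cite[Theorem~1.7]{RR}.

\begin{thm}[Reiher and R\"odl]\label{thm:RR}
For every linear uniform hypergraph $J$ and all $r$ and $n$ there are a linear hypergraph $J'$ and a system $\ccJ\subseteq\binom{J'}J$ with the following properties. Every $r$-colouring of $E(J')$ is constant on a member of $\ccJ$, and any at most $n$ members of $\ccJ$ belong to a forest of copies contained in $\ccJ$.
\end{thm}

A hypergraph has girth greater than $n$ if and only if it is linear and its edges form an $n$-acyclic family. We identify a $k$-partite $k$-uniform hypergraph of this kind with its shadow, whose cells are its edges. A subhypergraph is \emph{$n$-separated} if no path with at most $n$ edges, all outside the subhypergraph, joins two of its vertices. This relation is transitive, and it implies that the shadow of the subhypergraph is induced and $n$-convex.

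\begin{cor}\label{cor:RR}
For every ordered uniform hypergraph $J$ of girth greater than $n+1$ and every $r$ there is an ordered hypergraph $J'$ of girth greater than $n+1$ in which every $r$-colouring of the edges is constant on some $n$-separated ordered copy of $J$.
\end{cor}

\begin{proof}
Ignore the orderings first. Apply Theorem~\ref{thm:RR} with $n+1$, and delete all edges lying in no member of $\ccJ$. A cycle of length at most $n+1$, or a member together with a path of length at most $n$, is contained in a forest of copies. Such a forest has the same girth as $J$. Moreover, a path that leaves one of its copies and returns at another vertex closes a cycle with an edge of that copy. This proves the unordered statement.

For the orderings we follow~\cite{NRprob}. For some $\varepsilon>0$ and large $N$ there is a $|V(J)|$-uniform hypergraph of girth greater than $n+1$ with $N$ vertices and at least $N^{1+\varepsilon}$ edges. Insert a random copy of $J$ into each edge. The result $J^*$ has girth greater than $n+1$, and the inserted copies are $n$-separated. By a union bound over all $N!$ orderings, we can arrange that every ordering of $J^*$ orders some inserted copy correctly. Apply the unordered statement to $J^*$ and order the result arbitrarily.
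\end{proof}

An \emph{$i$-star} of a $k$-partite $k$-uniform hypergraph is the set of all edges through a vertex of $V_i$. In the next three statements all hypergraphs $X$, $X'$ are $k$-partite and $k$-uniform.

\begin{lemma}\label{lem:stars}
If $X$ has girth greater than $2n+2$ and $i\in[k]$, then there is $X'$ of girth greater than $n$ in which every edge colouring yields an $n$-convex copy of $X$ whose $i$-stars are either all monochromatic or all rainbow.
\end{lemma}

\begin{proof}
Order $V(X)\setminus V_i$ so that the classes are consecutive intervals. Each $i$-star, with its centre removed, then amounts to a set of edges equipped with $k-1$ linear orders. Let $\tau$ be such an ordered star containing all $i$-stars of $X$, let $t$ be its number of edges, and let $\Sigma$ be its $(t+1)$-fold lexicographic power. Then $\Sigma$ consists of $t$ blocks, each of which contains a monochromatic copy of $\tau$ whenever it is coloured with at most $t$ colours. If every block has more than $t$ colours, we can choose a rainbow transversal greedily. So every edge colouring of $\Sigma$ has a monochromatic or a rainbow copy of $\tau$.

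For every way of embedding each $i$-star of $X$ into $\Sigma$, take a new copy of $X$ and complete its $i$-stars accordingly to copies of $\Sigma$, using new vertices. Let $X^+$ be the disjoint union of the results. Define $J$ on the vertices of $X^+$ outside $V_i$ by taking the vertex sets of the completed stars, without their centres, as edges. Order $J$ so that every edge is ordered like $\Sigma$. A cycle of length $\ell$ in $J$ gives a cycle of length at most $2\ell$ in $X$, so $J$ has girth greater than $n+1$. Apply Corollary~\ref{cor:RR}, with one colour for each equivalence relation on $E(\Sigma)$, to obtain $J'$.

Construct $X'$ by turning every edge of $J'$ into a copy of $\Sigma$ according to its ordering, with a new centre. Here a vertex $v$ that occurs in the $j$-th class of this copy is replaced by $(v,j)$. Paths and cycles of $X'$ with non-central ends project to non-backtracking walks in $J'$ with at most as many edges. Therefore $X'$ has girth greater than $n$, and every $n$-separated ordered copy of $J$ gives an $n$-separated copy of $X^+$.

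A colouring of $E(X')$ induces an equivalence relation on $E(\Sigma)$ for each edge of $J'$. Choose an $n$-separated copy of $J$ on which this relation is constant, and a copy of $\tau$ in $\Sigma$ that is monochromatic or rainbow for it. The copy of $X$ in $X^+$ whose stars were all embedded into this copy of $\tau$ is as required.
\end{proof}

\begin{lemma}\label{lem:rainbow}
If $X$ has girth greater than $3n$, then there is $X'$ of girth greater than $n$ in which every colouring that gives intersecting edges different colours yields an $n$-convex rainbow copy of $X$.
\end{lemma}

\begin{proof}
For each ordered pair of distinct edges $e,f$ we define a piece. If a path with at most $n$ edges leads from $f$ to $e$, then the piece is the union of $f$ and the edges of a shortest such path, which may be trivial. Otherwise it consists of $f$ and one vertex of $e$. By the girth assumption the piece is $n$-separated. It contains $f$ and exactly one vertex of $e$, and it contains every edge that it meets in two vertices.

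Let $X'$ be the cover along these pieces, with a prime $p>|E(X)|^2$. It is linear by the last property. By Lemma~\ref{lem:glue} it has girth greater than $n$ and $n$-convex sheets. Along a coset of the generator belonging to $(e,f)$, the edge $f^\gamma$ stays fixed, while the $p$ edges $e^\gamma$ are distinct and share a vertex. So $e^\gamma$ and $f^\gamma$ have the same colour in at most a fraction $1/p$ of the sheets, and some sheet is rainbow.
\end{proof}

\begin{prop}\label{prop:linPL}
For all $k$ and $n$ there is $m$ such that every $X$ of girth greater than $m$ has a canonising $n$-system with clean intersections.
\end{prop}

\begin{proof}
We may assume that $X$ has at least two edges. Apply \eqref{eq:vertex} for each class in turn, then Lemma~\ref{lem:rainbow}, and then Lemma~\ref{lem:stars} for each class in turn. In \eqref{eq:vertex} the glued copies share at most one vertex, so all steps preserve linearity. If $m$ is large, we end with a hypergraph $Y$ of girth greater than $n+1$, and all copies provided by these steps are $(n+1)$-convex.

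Every colouring of $Y$ yields a copy of the hypergraph from Lemma~\ref{lem:rainbow} in which, for each $i$, the $i$-stars are all monochromatic or all rainbow. If they are rainbow for every $i$, then that lemma gives a rainbow copy of $X$. Otherwise the colour of an edge depends only on its vertex in some class $V_i$, and \eqref{eq:vertex} gives a canonical copy of $X$.

Now run the proof of Lemma~\ref{lem:clean}. The pieces are edges of $Y$, so $\widehat Y$ is linear and any two members of the resulting system meet within an edge of $\widehat Y$. An edge of $\widehat Y$ with two vertices in a member belongs to that member. Hence the intersections are clean.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
We repeat the construction of \S\ref{sec:PC} with the following changes. Let $G$ be a large ordered complete $k$-uniform hypergraph, let $\ccG$ consist of all order-preserving, not necessarily induced, copies of $F$ in $G$, and let $\ccA$ be the set of their edges. Proposition~\ref{prop:base}(ii) holds by the theorems of Erd\H os--Rado and Ramsey. We now require the members of a picture to intersect cleanly, and its cells are the edges of its members. Since $F$ is linear,
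\begin{equation}\label{eq:two}
\text{a cell with two vertices in a member is an edge of that member.}
\end{equation}
In particular, the members are induced in their union.

In Lemma~\ref{lem:PC} let $X$ be the hypergraph formed by the cells over $\alpha$. It is linear by \eqref{eq:two}. On each member consider the graph consisting of a clique on its cell over $\alpha$, if there is one, and isolated vertices otherwise. By \eqref{eq:two} these graphs are induced in their union, and all their vertex subsets are convex. So Lemma~\ref{lem:glue} shows that $X$ has girth greater than $m$, and we may use Proposition~\ref{prop:linPL} in place of Proposition~\ref{prop:PL}. Two copies of $\Pi$ now meet in at most one vertex or in a cell of both. By \eqref{eq:two} the new picture has clean intersections, and it is $n$-acyclic as before. By linearity we can always take $|S_\alpha|\in\{0,1,k\}$.

Finally, in the definition of $\Pi_0$ we use as pieces only the empty set, the single vertices, and the edges of $F'$. Then $\Pi_0$ has clean intersections, and every set $S_\beta$ is still a piece. The rest of the proof of Theorem~\ref{thm:main} applies unchanged.
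\end{proof}

\section{Concluding remarks}

For edge colourings of graphs and linear hypergraphs, our copies are glued along vertices and edges only. When the number of colours is large, all such forests must occur in every Ramsey hypergraph~\cite[\S1.2]{RR}, so in this sense Theorem~\ref{thm:linear} is best possible.

For general $A$ and $F$, Theorem~\ref{thm:main} allows gluing along arbitrary subsets of copies of $A$. We do not know whether single vertices and entire copies of $A$ always suffice. The obstacle is Lemma~\ref{lem:fold}, which lets cells share a contracted vertex together with any other common part. Consequently, Theorem~\ref{thm:main} need not preserve the girth when the coloured objects are larger than edges. It does not cover structures with functions either, and so it leaves open the question of Hubi\v cka and Kone\v cn\'y on Ramsey expansions of graphs of large girth~\cite[Question~8.3]{HK}. A folding operation that preserves linearity would be a natural first step. It might also make Theorem~\ref{thm:linear} independent of~\cite{RR} for $k\ge3$.

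\end{document}
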